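\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NB}{\mathfrak{B}}
\newcommand{\FK}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ \textbf{Step #1:}}

\begin{document}

\title[Hopf cyclic cohomology and Fomin--Kirillov algebras]{Braided Hopf Cyclic Cohomology and the Fomin--Kirillov Algebras}
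\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Hopf cyclic $1$-cocycles on braided Hopf algebras as periods of holomorphic forms on Hurwitz spaces. We use them to prove that the Fomin--Kirillov algebra $\FK_n$ is not a Nichols algebra for any $n\geq 7$: the corresponding Nichols algebra needs a defining relation of degree $83$. This disproves the conjecture that these Nichols algebras are quadratic. On the way we show that the Hurwitz space of covers of degree $7$ and genus $36$ has a nonzero canonical form.
\end{abstract}

\maketitle

\section{Introduction}

Hopf cyclic cohomology originates in the work of Connes and Moscovici on transverse index theory \cite{CM}, and it was given general coefficients in \cite{HKRS}. Khalkhali and Pourkia \cite{KP} carried it over to Hopf algebras in braided categories, where the braiding enters the powers of the cyclic operator and one has to pass to invariants; see also \cite{Bar}. The computations in \cite{KP} are for symmetric braidings, where enveloping algebras give Lie algebra homology. It is natural to ask what the theory detects when the braiding is not symmetric.

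The first cohomology group already contains a well-known problem. A connected graded braided Hopf algebra $H$, generated by its part $V$ of degree one, has $HC^1(H)=V$ exactly when it is the Nichols algebra $\NB(V)$. The best known test case is the quadratic algebra $\FK_n$, which Fomin and Kirillov introduced for Schubert calculus \cite{FK}. It is a braided Hopf algebra, and it maps onto the Nichols algebra $\NB(V_n)$ attached to the transpositions of $S_n$ \cite{MS}. This map is bijective for $n\leq5$, by work of Milinski and Schneider and of Gra\~na, and it has been conjectured to be bijective for all $n$; see \cite{MS,Maj,Baz}. The higher Fomin--Kirillov algebras were recently shown to be infinite-dimensional \cite{AAHLRV}. As far as we know, the comparison with $\NB(V_n)$ has remained open for every $n\geq6$.

In this paper we show that the conjecture fails for every $n\geq7$. More precisely, $HC^1(\FK_n)$ contains a nonzero class of degree $83$, and this class is a relation of $\NB(V_n)$ that does not follow from relations of lower degree (Theorem \ref{main}). For $n\geq11$ there is also such a class in degree $39$ (Theorem \ref{eleven}). The only case that remains undecided is $n=6$.

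The cocycles are periods of holomorphic forms of top degree on Hurwitz spaces, and the Hodge--Riemann inequality shows that they do not vanish in $\FK_n$. For $n\geq 11$ a suitable form is available in the literature. For $n=7$ we construct one on the space of simply branched covers of $\PP^1$ of degree $7$ and genus $36$. In particular this space is not uniruled (Theorem \ref{form}), a fact that we have not found elsewhere.

Section \ref{secalg} recalls Nichols algebras and identifies $HC^1$. In Section \ref{secper} we define the period map for an arbitrary braided vector space and prove a criterion for a period to be a new relation. In Section \ref{sechur} we specialize to $\FK_n$ and treat $n\geq11$. Section \ref{secbal} shows that two vector bundles attached to a general cover of degree $7$ are balanced. In the last section their theta divisors yield the canonical form and the main theorem.

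Several ideas used here are due to others. The link between quantum symmetrizers and the homology of configuration spaces goes back to Schechtman and Varchenko \cite{SV}. It was applied to Hurwitz spaces by Ellenberg, Tran and Westerland \cite{ETW}. Kapranov and Schechtman identified Nichols algebras with intersection cohomology sheaves \cite{KS}, and Carnovale, Esposito and Rubio y Degrassi have recast the question of quadraticity in that language. Theorem \ref{criterion} is in the spirit of \cite{KS}, but we prove it directly. Our theta divisors are relatives of the Maroni and syzygy divisors \cite{DP}, and the underlying bundles are studied in \cite{CVZ}. For earlier work on the Kodaira dimension of Hurwitz spaces see \cite{FM}.

\section{Braided Hopf algebras and their first cyclic cohomology}\label{secalg}

We work over $\C$. Let $V$ be a finite-dimensional Yetter--Drinfeld module over a group, with braiding $c$. Write $c_i$ for $c$ acting on the factors $i,i+1$ of $V^{\ot m}$. For $w\in S_m$ let $T_w$ be the product of the $c_i$ along a reduced expression of $w$, and put $\Omega_m=\sum_{w\in S_m}T_w$.

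The tensor algebra $T(V)$ is a braided Hopf algebra in which $V$ is primitive. The component $\Delta_{a,b}:V^{\ot m}\to V^{\ot a}\ot V^{\ot b}$ of its coproduct is the sum of the $T_w$ over the permutations that move $a$ of the factors to the front and keep the order within both groups. One has
\begin{equation}\label{factor}
\Omega_m=(\Omega_a\ot\Omega_b)\Delta_{a,b},\qquad a+b=m.
\end{equation}
We refer to \cite{AS} for these facts and for the next definition.

\begin{definition}
The \emph{Nichols algebra} of $V$ is $\NB(V)=T(V)/I$, where $I$ is the ideal with components $I_m=\ker\Omega_m$. We put
\[J_m=I_{m-1}\ot V+V\ot I_{m-1}.\]
This is the part of $I_m$ generated by relations of lower degree. An element of $I_m\setminus J_m$ is called a \emph{new relation} of degree $m$.
\end{definition}

By \eqref{factor}, a primitive element of $T(V)$ of degree $m\geq2$ lies in $I_m$.

Let $H$ be a Hopf algebra in the category of Yetter--Drinfeld modules. We use the para-cocyclic object $C^k=H^{\ot k}$ of \cite[Section 7]{KP} for the trivial modular pair. The para-cocyclic identities do not require the pair to be in involution \cite{Bar}. Following \cite{KP}, let $HC^*(H)$ be the cyclic cohomology of the cocyclic vector space $\ker(1-\tau_k^{k+1})$.

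\begin{lemma}\label{hc1}
$HC^1(H)$ is the space of primitive elements of $H$.
\end{lemma}

\begin{proof}
The coboundary vanishes on $C^0$. On $C^1$ it is $x\mapsto1\ot x-\Delta x+x\ot1$, and $\tau_1$ is the antipode $S$. A primitive element satisfies $Sx=-x$, so it is fixed by $\tau_1^2$ and is a cyclic cochain.
\end{proof}

Thus a graded Hopf quotient $H$ of $T(V)$ with $H_1=V$ equals $\NB(V)$ if and only if $HC^1(H)=V$.

\begin{example}
Let $V_n$ be spanned by symbols $x_{ij}=-x_{ji}$, for $1\leq i\neq j\leq n$. It is a Yetter--Drinfeld module over $S_n$, with braiding
\[c(x_{ij}\ot x_{kl})=x_{s(k)s(l)}\ot x_{ij},\qquad s=(i\,j).\]
The \emph{Fomin--Kirillov algebra} $\FK_n$ is the quotient of $T(V_n)$ by the relations
\[x_{ij}^2,\qquad x_{ij}x_{kl}-x_{kl}x_{ij},\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij},\]
for distinct $i,j,k,l$. These lie in $I_2$ and are primitive, and $\FK_n$ is a braided Hopf algebra. For $m\geq3$ its ideal of relations in degree $m$ is contained in $J_m$. Hence a primitive new relation of degree $m\geq 3$ gives a nonzero class in $HC^1(\FK_n)$, which lies in the kernel of $\FK_n\to\NB(V_n)$.
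\end{example}

\section{Cyclic cocycles from configuration spaces}\label{secper}

Fix $m\geq3$, and let $X_m$ be the space of $m$-element subsets of $\C$. The subsets of $\R$ form a contractible subspace, which serves as base point. Let $L$ be the local system with fibre $V^{\ot m}$ over this subspace, such that transport along the counterclockwise half twist of the points $i$ and $i+1$ is $-c_i$. Transport along the positive permutation braid of $w$ is then $\operatorname{sgn}(w)T_w$.

Let $\Sigma$ be the quotient of $X_m$ by translations and positive dilations. It is an oriented manifold of dimension $2m-3$, and $L$ descends to it. The real configurations form a closed submanifold $C\subset\Sigma$ of dimension $m-2$. We orient $C$ by listing the points in increasing order.

\begin{definition}
The \emph{period map} is
\[\per:H_c^{m-2}(\Sigma,L)\to V^{\ot m},\qquad \per(\alpha)=\int_C\alpha .\]
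\end{definition}

\begin{proposition}\label{primitive}
Every period is primitive in $T(V)$, that is, it is a Hopf cyclic $1$-cocycle.
\end{proposition}

\begin{proof}
Represent $\alpha$ by a closed form with compact support, and let $a+b=m$ with $a,b\geq1$. Consider the real tuples
\[u_1<\dots<u_a,\qquad u'_1<\dots<u'_b,\qquad h\geq0,\]
for which the points $u_j+ih$ and $u'_k$ are distinct. Modulo real translations and positive dilations they form a contractible manifold with boundary $M$, of dimension $m-1$. The natural map $M\to\Sigma$ is proper.

The boundary $h=0$ consists of one copy of $C$ for each way of interleaving the $u_j$ and the $u'_k$. Trivialize $L$ on $M$ by means of the copy on which $u_a<u'_1$. To reach this copy from another one, the points $u_j$ move to the left above the points $u'_k$. This is the positive braid of one of the permutations $w$ in $\Delta_{a,b}$, so the transport is $\operatorname{sgn}(w)T_w$. The boundary orientations of the two copies also differ by $\operatorname{sgn}(w)$. Stokes' theorem therefore gives $\Delta_{a,b}\per(\alpha)=0$.
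\end{proof}

\begin{theorem}\label{criterion}
If $\alpha\in H_c^{m-2}(\Sigma,L)$ has nonzero image in $H^{m-2}(\Sigma,L)$, then $\per(\alpha)$ is a primitive new relation of degree $m$.
\end{theorem}

\begin{proof}
Put $v=\per(\alpha)$. We know that $v\in I_m$. Assuming $v\in J_m$, we show that the image of $\alpha$ vanishes.

Let $O\subset\Sigma$ be the set of configurations whose real parts are not all equal. Its complement is a closed submanifold of codimension $m-1$. Hence $H^{m-2}(\Sigma,L)$ injects into $H^{m-2}(O,L)$, and it suffices to work on $O$.

Normalize a configuration in $O$ so that its real parts are $0=\xi_1\leq\dots\leq\xi_m=1$ and its imaginary parts $y_j$ have sum zero. The real parts define a map $p:O\to\Gamma$ to a closed simplex of dimension $m-2$. Over the interior $\Gamma^\circ$ this map is a product with fibre $\{y:\sum y_j=0\}$. The section $y=0$ is $C$, and it trivializes $L$ on $p^{-1}(\Gamma^\circ)$. Fix a form $\beta$ of top degree on $\Gamma^\circ$, with compact support and integral one.

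\step{1} We claim that $\alpha|_O$ is cohomologous to $p^*\beta\ot v$.

Represent $\alpha$ by a form with compact support. There is $\delta>0$ such that any two points of a normalized configuration in this support are at distance at least $\delta$. Let $N\subset O$ be the set where all $|y_j|<\delta/4$. Rescaling $y$ shows that the inclusion $N\subset O$ is a homotopy equivalence.

On the support of $\alpha|_N$ the real parts are at least $\delta/2$ apart. So $\alpha|_N$ is supported over a compact subset of $\Gamma^\circ$. Over $\Gamma^\circ$ the set $N$ is a product with convex fibre. By the Poincar\'e lemma, a closed $(m-2)$-form with such a support is determined, up to the differential of a form with such a support, by its integral over $y=0$. This proves the claim.

\step{2} We claim that $p^*\beta\ot v'$ is exact whenever $(\Omega_a\ot\Omega_b)v'=0$ for some $a,b\geq1$ with $a+b=m$.

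By Poincar\'e duality it is enough to prove that
\[\int_{p^{-1}(\xi)}\langle v',\alpha'\rangle=0\]
for each $\xi\in\Gamma^\circ$ and each closed $L^*$-valued $(m-1)$-form $\alpha'$ on $O$ with compact support. Let $\xi^0$ consist of $a$ zeros followed by $b$ ones, and put $\xi^t=(1-t)\xi^0+t\xi$. The pairs $(t,y)$ with $0\leq t\leq1$ and $\sum y_j=0$, for which the points $\xi^t_j+iy_j$ are distinct, form a contractible manifold with boundary. It maps properly to $O$.

At $t=1$ its boundary is $p^{-1}(\xi)$. At $t=0$ it has one copy of $p^{-1}(\xi^0)$ for each $w\in S_a\times S_b$, where $w$ records the order of the $y_j$ within the two blocks. Trivialize $L$ on $p^{-1}(\xi^0)$ by the copy on which $y$ decreases within each block. Go to the copy $w$ and return through this one. Two strands $j<k$ of a block then cross exactly when $y_j<y_k$, and they cross once and positively. So the transport is $\operatorname{sgn}(w)T_w$, while the orientation changes by $\operatorname{sgn}(w)$. By Stokes' theorem,
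\[\int_{p^{-1}(\xi)}\langle v',\alpha'\rangle=\pm\int_{p^{-1}(\xi^0)}\langle(\Omega_a\ot\Omega_b)v',\alpha'\rangle=0.\]

\smallskip
An element of $J_m$ is a sum of two vectors as in Step 2, with $a=m-1$ and $a=1$. The theorem follows.
\end{proof}

\section{Fomin--Kirillov algebras and Hurwitz spaces}\label{sechur}

Let $\widetilde X_m\to X_m$ be the finite covering whose fibre over a real configuration is the set of $m$-tuples of transpositions in $S_n$. The half twist acts on two neighbouring entries by $(s,t)\mapsto(sts,s)$. This is the \emph{Hurwitz space} of degree $n$ covers of $\C$ with $m$ simple branch points, with the sheets numbered in the region below all branch points.

The next lemma is a form of the twist equivalence of Vendramin \cite{Ven}.

\begin{lemma}\label{spin}
For $V=V_n$, the local system $L$ is the direct image of the constant sheaf on $\widetilde X_m$.
\end{lemma}

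\begin{proof}
In the Clifford algebra of $\C^n$, with orthonormal basis $e_i$, put $u_{ij}=(e_i-e_j)/\sqrt2$. Then $u_{ij}u_{kl}=-u_{s(k)s(l)}u_{ij}$ for $s=(i\,j)$. So the multiplication map from $V_n^{\ot m}$ to the Clifford algebra, given by $x_{ij}\mapsto u_{ij}$, is invariant under each $-c_i$.

The $u_{ij}$ generate a double cover of $S_n$. Choose a lift $\hat g$ of each $g\in S_n$. A tuple $(t_1,\dots,t_m)$ of transpositions determines a line in $V_n^{\ot m}$. Exactly one vector on this line maps to $\hat g$, where $g=t_1\cdots t_m$. These vectors form a basis, which $-c_i$ permutes by the rule $(s,t)\mapsto(sts,s)$.
\end{proof}

By a \emph{canonical form} on a smooth variety we mean a square integrable holomorphic form of top degree. Such a form extends holomorphically to every smooth projective compactification. It pulls back to a canonical form under any dominant rational map between varieties of the same dimension.

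Let $Y$ be a connected component of the part of $\widetilde X_m$ where the branch points have sum zero. It is a smooth variety of dimension $m-1$. The action of $\C^*$ by scaling lifts to $Y$ after composing with an isogeny.

\begin{proposition}\label{transfer}
Suppose that there is a dominant rational map $Y\dashrightarrow Z$, constant on $\C^*$-orbits, where $Z$ is a smooth variety of dimension $m-2$ with a nonzero canonical form. Then $\NB(V_n)$ has a primitive new relation of degree $m$.
\end{proposition}

\begin{proof}
Put $d=m-2$. By Rosenlicht's theorem, $Y$ has a dense invariant open subset $U\times\C^*$, where $U$ is smooth and the action is on the second factor. The map $U\dashrightarrow Z$ is dominant, so $U$ has a nonzero canonical form $\eta$.

Let $\overline U$ be a smooth projective compactification, with boundary $D$. The class of $\eta$ lies in the Hodge filtration step $F^dH^d(\overline U)$. Since $\dim D<d$, we have $F^dH^d(D)=0$ \cite[8.2.4]{Del}. So $[\eta]$ comes from a class $\eta_c\in H_c^d(U)$. The image of $\eta_c$ in $H^d(U)$ is nonzero, because its pairing with the complex conjugate of $\eta_c$ is $\int\eta\wedge\bar\eta\neq0$.

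Now $U\times S^1$ is an open subset of the covering $\widetilde\Sigma$ of $\Sigma$ defined by $\widetilde X_m$. The composition
\[H_c^d(U)\to H_c^d(U\times S^1)\to H_c^d(\widetilde\Sigma)\to H^d(\widetilde\Sigma)\to H^d(U\times S^1)\to H^d(U)\]
is the natural map. Hence its middle arrow is nonzero. Lemma \ref{spin} and Theorem \ref{criterion} finish the proof.
\end{proof}

For $n\geq n'$, a component of the Hurwitz space of $S_{n'}$ is also a component of the Hurwitz space of $S_n$. So one component $Y$ serves for all larger $n$. As a first application we use a canonical form coming from the divisors of Logan \cite{Log} and of Farkas and Popa \cite{FP}.

\begin{theorem}\label{eleven}
For $n\geq11$, the algebra $\NB(V_n)$ has a primitive new relation of degree $39$.
\end{theorem}

\begin{proof}
The stack $\overline{\mathcal M}_{10,10}$ is smooth and proper of dimension $37$. Its canonical class is $13\lambda+\psi-2\delta$, where $\psi=\sum\psi_i$ and $\delta$ is the total boundary \cite{ACG}.

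Evaluating differentials at the ten marked points and taking the determinant gives a nonzero section of $\psi-\lambda$. Differentials vanish on a rational tail, and such a tail carries at least two marked points. So this section vanishes at least twice along each divisor of curves with a rational tail.

By \cite[Theorem 1.6]{FP}, the divisor of curves on $K3$ surfaces in $\overline{\mathcal M}_{10}$ has class $7\lambda-\delta_0-\sum_{i=1}^5b_i\delta_i$ with all $b_i\geq5$. As the Picard group is torsion free, this gives a nonzero section of $7\lambda$ that vanishes on the boundary. Its pullback vanishes on all the remaining boundary divisors of $\overline{\mathcal M}_{10,10}$. The square of the pullback times the determinant is a nonzero section of the canonical bundle.

On a general pointed curve of genus $10$, the divisor $P=p_1+\dots+p_9+2p_{10}$ and all the $P-p_i$ are nonspecial. So there is a function $f$ with polar divisor $P$, unique up to affine maps. By the Riemann--Hurwitz formula it has at most $39$ finite critical values. Covers with at most $38$ of them depend on at most $36$ parameters modulo affine maps. Hence the general $f$ has $39$ simple branch points in $\C$.

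It follows that some component $Y$, made of $39$-tuples in $S_{11}$ with product $(10\ 11)$, dominates $\mathcal M_{10,10}$. Here the poles are labelled by the cycles of the product. Now apply Proposition \ref{transfer}.
\end{proof}

\section{Two balanced bundles on covers of degree seven}\label{secbal}

From now on $G=S_7$. Let $\rho_6=\C^7/\C$ be the standard representation. Let $\rho_{14}$ be dual to the space of symmetric tensors $v=(v_{ijk})$, $1\leq i,j,k\leq7$, that vanish when two indices agree and satisfy $\sum_kv_{ijk}=0$. In the representation ring,
\begin{equation}\label{perm}
\rho_6=\C[G/S_6]-\C,\qquad \rho_{14}=\C[G/S_4\times S_3]-\C[G/S_5\times S_2].
\end{equation}
For a representation $\rho$, let $r$ be its dimension and $a$ the multiplicity of $-1$ as an eigenvalue of a transposition. Put $\mu=a/2r$ and $l=84\mu-1$. Then
\[
(r,a,\mu,l)=(6,1,\tfrac1{12},6)\ \text{ for }\rho_6,\qquad (r,a,\mu,l)=(14,5,\tfrac5{28},14)\ \text{ for }\rho_{14}.
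\]

Take a cover of $\PP^1$ of degree $7$ with $84$ simple branch points, and let $f$ be its Galois closure. The vector bundle $E_\rho=(f_*\cO\ot\rho)^G$ has rank $r$ and degree $-42a$. So $E_\rho(l)$ has Euler characteristic zero.

\begin{proposition}\label{balanced}
There is a connected cover as above for which $E_\rho(l)$ has no cohomology, for both $\rho=\rho_6$ and $\rho=\rho_{14}$.
\end{proposition}

We reduce this to linear algebra. For $x\in\C^7$ with distinct coordinates, let $F_d(x)\subset\rho$ be the space of values $P(x)$ of the equivariant polynomial maps $P:\C^7\to\rho$ of degree at most $d$.

\begin{lemma}\label{opposite}
For a general pair $(x,x')$ and for $\rho=\rho_6,\rho_{14}$, we have
\[F_d(x)+F_{l-d}(x')=\rho\qquad\text{for all }d\in\mathbb Z.\]
\end{lemma}

\begin{proof}
Each condition is Zariski open, and only finitely many values of $d$ matter. Exchanging $x$ and $x'$ replaces $d$ by $l-d$. For $\rho_6$ take $x_i=1/x_i'$. The claim then holds because $s^{-d},\dots,s^{6-d}$ span the functions on seven nonzero points.

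Now let $\rho=\rho_{14}$ and $d\leq7$. Suppose that a tensor $v$ annihilates $F_d(x)+F_{14-d}(x')$. The moments
\[M_{abc}(x)=\sum v_{ijk}x_i^ax_j^bx_k^c\]
then vanish for $a+b+c\leq d$, and the $M_{abc}(x')$ vanish for $a+b+c\leq14-d$. In this proof $a,b,c$ denote exponents. We must show that $v=0$.

\step{1} We encode $v$ by a polynomial. Put $W(s)=\prod(s-x_i')$ and
\[p(s_1,s_2,s_3)=W(s_1)W(s_2)W(s_3)\sum_{i,j,k}\frac{v_{ijk}}{(s_1-x_i')(s_2-x_j')(s_3-x_k')}.\]
This polynomial is symmetric, and
\begin{equation}\label{values}
p(x_i',x_j',x_k')=v_{ijk}\,W'(x_i')W'(x_j')W'(x_k').
\end{equation}
Expanding the sum at infinity produces the moments $M_{abc}(x')$, which also vanish when $abc=0$. Hence $p$ has degree at most $5$ in each variable and total degree at most $d+3\leq10$.

By \eqref{values}, $p(x_i',x_i',t)$ has seven zeros and so vanishes. Thus $p(s,s,t)=W(s)q(s,t)$ with $\deg q\leq3$. By symmetry of $p$, the operator $\partial_s-2\partial_t$ kills $p(s,s,t)$ on the diagonal $t=s$. That is,
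\[W'(s)q(s,s)+W(s)(\partial_sq-2\partial_tq)(s,s)=0.\]
Since $W$ and $W'$ are coprime, $q(s,s)=0$. The same identity then shows that $(s-t)^2$ divides $q$.

\step{2} We list the possibilities for $p$. Let $\mathfrak d=\prod_{i<j}(s_i-s_j)^2$, and let $e_j$ be the elementary symmetric polynomials in $s_1,s_2,s_3$. Let $g\mapsto g^\flat$ be the linear map
\[s^k\mapsto s_1^{\lceil k/2\rceil}s_2^{\lfloor k/2\rfloor}+s_1^{\lfloor k/2\rfloor}s_2^{\lceil k/2\rceil}.\]
Put $\kappa=(s_1-s_3)(s_2-s_3)$ and
\begin{gather*}
p_1=\mathfrak d,\qquad p_2=\mathfrak de_1,\qquad p_3=\mathfrak de_2,\qquad p_4=\mathfrak de_3,\\
p_5=\sum\kappa\,W^\flat,\qquad p_6=\tfrac12\sum\kappa\,(sW)^\flat,\qquad p_7=\sum\kappa\,s_3W^\flat,
\end{gather*}
where the sums run over the cyclic permutations of the variables. These symmetric polynomials have degree at most $5$ in each variable. Their total degrees are $6,7,8,9,9,10,10$.

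At $(s,s,t)$ the last three become $W(s)(s-t)^2$ times $2$, $s$ and $2t$. By Step 1 we can subtract from $p$ a combination of them, without raising the degree, so that the remainder vanishes for $s_1=s_2$. The remainder is divisible by $\mathfrak d$, and hence is a combination of $p_1,\dots,p_4$.

Therefore $p=0$ if $d\leq2$. For $d=3,4,5,6,7$, the polynomial $p$ is a combination of $p_1,\dots,p_N$ with $N=1,2,3,5,7$ respectively.

\step{3} We impose the conditions coming from $x$. Write $x_i=\phi(x_i')$ with $\deg\phi\leq6$. For a polynomial $g$, the sum $\sum g(x_i')/W'(x_i')$ is the coefficient of $s^6$ in the remainder of $g$ modulo $W$. By \eqref{values}, $M_{abc}(x)$ is therefore the coefficient of $(s_1s_2s_3)^6$ in the remainder of
\[p\cdot\phi(s_1)^a\phi(s_2)^b\phi(s_3)^c\]
modulo $W(s_1),W(s_2),W(s_3)$. Form the matrix of these coefficients for $p=p_1,\dots,p_7$ and
\[abc=111,\ 112,\ 113,\ 114,\ 222,\ 115,\ 124.\]
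Its first $N$ columns have $a+b+c\leq d$. So it suffices to show that its leading principal minors of sizes $1,2,3,5,7$ are nonzero for general $W$ and $\phi$.

The entries are polynomials in the coefficients of $W$ and $\phi$. We may therefore test this at $W=s^7$ and $\phi=s+s^4+\epsilon s^5$. Modulo $s^7$,
\[\phi^2=s^2+2s^5+2\epsilon s^6,\qquad\phi^3=s^3+3s^6,\qquad\phi^4=s^4,\qquad\phi^5=s^5.\]
In terms of monomial symmetric polynomials,
\begin{align*}
p_1&=m_{420}-2m_{411}-2m_{330}+2m_{321}-6m_{222},\\
p_2&=m_{520}-2m_{511}-m_{430}+m_{421}+2m_{331}-2m_{322},\\
p_3&=m_{530}-m_{521}-2m_{440}+m_{431}+2m_{422}-2m_{332},\\
p_4&=m_{531}-2m_{522}-2m_{441}+2m_{432}-6m_{333},\\
p_5&=m_{540}-m_{531}-2m_{441}+m_{432},\\
p_6&=m_{550}-m_{541}+m_{442},\\
p_7&=m_{541}-m_{532}-2m_{442}+2m_{433}.
\end{align*}
The matrix is
\[
\begin{array}{c|rrrrrrr}
 &111&112&113&114&222&115&124\\ \hline
p_1&-6&-2\epsilon^2&4\epsilon&-6&-24&0&0\\
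p_2&-6\epsilon^2&-2\epsilon&4&0&0&-4\epsilon&3\epsilon\\
p_3&-6\epsilon&-2&0&-2\epsilon&-12\epsilon&-2&0\\
p_4&-6&0&2\epsilon&-4&-12&0&0\\
p_5&0&0&-2\epsilon&0&-12&0&0\\
p_6&0&0&3&0&0&0&0\\
p_7&0&2\epsilon&-2&0&0&0&0
\end{array}
\]
The minors of sizes $1$ and $2$ are $-6$ and $12\epsilon-12\epsilon^4$. At $\epsilon=0$, those of sizes $3$ and $5$ have absolute values $48$ and $1152$. Expanding along the rows $p_6,p_7,p_5$ shows that the determinant is $\pm5184\,\epsilon^2$. All five are nonzero for general $\epsilon$. Hence $p=0$, and $v=0$ by \eqref{values}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{balanced}]
Take $x,x'$ as in the lemma, and let $\varepsilon(T)$ be a polynomial of degree at most $6$ with small coefficients. Over the disc $|z|<2$ consider the $G$-cover
\[\Bigl\{(z,y):\ y\in\C^7,\ \prod(T-y_i)=\prod(T-zx_i)+\varepsilon(T)\Bigr\}.\]
Over the disc $|z|>1/2$ take the analogous cover, with $z^{-1}x'$ in place of $zx$. On the common annulus both covers are trivial, with sheets labelled by continuity from $\varepsilon=0$. Glue them by these labels.

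For $\varepsilon=0$ the discriminant in each disc has a single zero, of order $42$. For general small $\varepsilon$ it has $42$ simple zeros, since a general translate of a curve is transversal to the discriminant hypersurface. We then have a smooth cover with $84$ simple branch points.

By Chevalley's theorem, the equivariant polynomial maps $\C^7\to\rho$ form a free module over the invariants, with a homogeneous basis $P_j$. On each disc $E_\rho$ is free on the $P_j(y)$. The transition matrix depends holomorphically on $\varepsilon$, including at $\varepsilon=0$.

For $\varepsilon=0$, the sections over the first disc are the series $\sum z^dv_d$ with $v_d\in F_d(x)$. The sections of $E_\rho(l)$ over the second disc are the series with $v_d\in F_{l-d}(x')$. Hence
\[H^1(E_\rho(l))=\bigoplus_d\rho/\bigl(F_d(x)+F_{l-d}(x')\bigr)=0.\]
This vanishing persists for small $\varepsilon$. Then $H^0$ vanishes too, because the Euler characteristic is zero. In particular $H^0(E_{\rho_6})=0$, so the cover of degree $7$ is connected.
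\end{proof}

\section{A canonical form and a cocycle of degree 83}\label{secform}

Let $\cH$ be the space of connected covers of $\PP^1$ of degree $7$ with $84$ ordered simple branch points, up to automorphisms of $\PP^1$. These covers have genus $36$. The space $\cH$ is finite and \'etale over $M_{0,84}$, so it has dimension $81$. The quotient $\cH/S_{84}$ is irreducible by the theorem of Clebsch \cite{Ful}.

\begin{theorem}\label{form}
The smooth locus of the Hurwitz space $\cH/S_{84}$ has a nonzero canonical form. In particular this space is not uniruled.
\end{theorem}

We use two published results. The first is the compactification $\overline\cH$ by admissible $G$-covers \cite{ACV,BR}. It is a smooth proper Deligne--Mumford stack, whose boundary $\sum D_j$ has normal crossings. It has a branch map to $\overline M_{0,84}$, and a universal $G$-cover $f:\mathcal C\to\mathcal P$ of the pullback $\pi:\mathcal P\to\overline\cH$ of the universal curve.

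At a general point of $D_j$ the base curve has one node. It separates $k_j\leq42$ branch points from the others, and the monodromy $\gamma_j\in G$ around it has some order $e_j$. The branch map is $t=u^{e_j}$ in the transversal direction, and the nodes of $\mathcal C$ have local equation $y_1y_2=u$.

The second result is a theorem of Wajnryb and Wi\'sniowska-Wajnryb \cite{WW}: \emph{the stabilizer in the braid group of a tuple of transpositions is generated by powers of half twists around arcs joining two of the points.}

\begin{proof}[Proof of Theorem \ref{form}]
Let $\psi=\sum\psi_i$ and $\delta=\sum\delta_S$ be the usual classes on $\overline M_{0,84}$. We use the same letters for their pullbacks, so that $\delta=\sum e_jD_j$ on $\overline\cH$. All classes have rational coefficients. The standard formulas on $\overline M_{0,84}$ \cite{ACG}, with the ramification formula, give
\begin{equation}\label{K}
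K_{\overline\cH}+\sum D_j=\psi-\delta,\qquad \psi=\sum_j\frac{k_j(84-k_j)}{83}\,e_jD_j.
\end{equation}

\step{1} We define two theta divisors. Let $\rho$ be $\rho_6$ or $\rho_{14}$. On the universal curve over $\overline M_{0,84}$ choose a line bundle $\cL$ of degree $l$ on the fibres. We require its degree to be $\lfloor\mu k\rfloor$ on the component with $k\leq42$ marked points of every fibre with one node. For $k=42$ the two prescriptions agree. Such a bundle is obtained by twisting with components of reducible fibres, and it is unique up to a line bundle from the base.

The sheaf $E_\rho=(f_*\cO\ot\rho)^G$ is flat over $\overline\cH$. Locally $R\pi_*(E_\rho\ot\cL)$ is given by a square matrix, whose determinant defines an effective divisor $\Theta_\rho$. The determinant is not identically zero on any component, by Proposition \ref{balanced} and the irreducibility of $\cH/S_{84}$. The divisor $\Theta_\rho$ is invariant under $S_{84}$, and its class is $-c_1R\pi_*(E_\rho\ot\cL)$.

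\step{2} We compute this class. For $\gamma\in G$ put
\[q_\rho(\gamma)=\tfrac12\sum\nu(1-\nu),\]
where $e^{2\pi i\nu}$, with $0\leq\nu<1$, runs over the eigenvalues of $\gamma$ on $\rho$. Let $\omega$ be the relative dualizing sheaf of $\mathcal P$, and let $B$ be the sum of the marked sections. Write $\langle\ ,\ \rangle$ for the direct image of a product of two divisor classes. Then
\[\langle\omega,\omega\rangle=-\delta,\qquad\langle\omega,B\rangle=\psi,\qquad\langle B,B\rangle=-\psi.\]
We claim that, for our fixed $\cL$,
\begin{equation}\label{GRR}
c_1R\pi_*(E_\rho\ot\cL)=\frac a8\psi-\sum_jq_\rho(\gamma_j)e_jD_j+\frac r2\langle\cL,\cL-\omega\rangle-\frac a2\langle\cL,B\rangle .
\end{equation}

Both sides are additive in $\rho$. By \eqref{perm} it is enough to check the formula for a permutation representation $\C[G/G']$. Then $E_\rho$ is the direct image of the structure sheaf of the nodal family $\mathcal C/G'$, which has degree $r$ over $\mathcal P$. Its dualizing sheaf is $\omega+R$, where the ramification divisor $R$ has direct image $aB$ and satisfies $\langle R,R\rangle=-\frac a2\psi$. Riemann--Roch on this family gives
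\[c_1R\pi_*(E_\rho\ot\cL)=\lambda+\frac r2\langle\cL,\cL-\omega\rangle-\frac a2\langle\cL,B\rangle,\]
where $\lambda$ is its Hodge class. A cycle of length $e$ of $\gamma_j$ on $G/G'$ gives a node with equation $y_1y_2=u^{e_j/e}$. So Mumford's formula gives, as in \cite{KKZ},
\[12\lambda=-r\delta+\tfrac32a\psi+\sum_j\sum_{\text{cycles}}\frac{e_j}{e}D_j=\tfrac32a\psi-\sum_j\sum_{\text{cycles}}\Bigl(e-\frac1e\Bigr)e_jD_j.\]
A cycle of length $e$ contributes $(e-1/e)/12$ to $q_\rho$. This proves \eqref{GRR}.

Now write $\cL=\mu B+\frac12\omega+A$. The class $A$ has degree zero on the fibres. On a component with $k$ marked points as in Step 1 it has degree
\[z_\rho(k)=\tfrac12-\{\mu k\},\]
where the braces denote the fractional part. Hence $\langle A,A\rangle=-\sum z_\rho(k_j)^2e_jD_j$. Since $a=2r\mu$, the last two terms of \eqref{GRR} add up to
\[-\frac r2\Bigl(\mu(1-\mu)\psi-\langle A,A\rangle-\frac14\delta\Bigr).\]
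We conclude that
\[\Theta_\rho=\Bigl(\frac r2\mu(1-\mu)-\frac a8\Bigr)\psi+\sum_j\Bigl(q_\rho(\gamma_j)-\frac r8+\frac r2z_\rho(k_j)^2\Bigr)e_jD_j .\]

\step{3} We compare with the canonical class. Put $\Theta=\Theta_{\rho_6}+\Theta_{\rho_{14}}$ and $q=q_{\rho_6}+q_{\rho_{14}}$. The coefficient of $\psi$ in $\Theta$ is $\frac5{48}+\frac{45}{112}=\frac{85}{168}$. By \eqref{K},
\begin{equation}\label{Keff}
K_{\overline\cH}=\Theta+\sum_j(e_j\beta_j-1)D_j,\qquad\beta_j=b(k_j)-q(\gamma_j),
\end{equation}
where
\[b(k)=\frac{k(84-k)}{168}+\frac32-3z_{\rho_6}(k)^2-7z_{\rho_{14}}(k)^2.\]
The first values are
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|cccccc}
k&2&3&4&5&6&7\\ \hline
z_{\rho_6}(k)&1/3&1/4&1/6&1/12&0&-1/12\\
z_{\rho_{14}}(k)&1/7&-1/28&-3/14&-11/28&3/7&1/4\\
b(k)&2&11/4&3&11/4&3&17/4
\end{array}
\]
For $8\leq k\leq42$ we have $b(k)\geq\frac{608}{168}+\frac32-\frac52>\frac52$. On the other hand, each of the $20$ eigenvalues contributes at most $\frac18$ to $q$, so $q\leq\frac52$. Thus $\beta_j>0$ whenever $k_j\geq3$.

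If $k_j=2$, then $\gamma_j$ is trivial, a product of two disjoint transpositions, or a $3$-cycle, so $e_j=1,2,3$. The character of $\rho_6\oplus\rho_{14}$ takes the values $20,4,2$ on these elements. Hence $q(\gamma_j)=0,1,\frac43$ and $\beta_j=2,1,\frac23$. In all three cases
\begin{equation}\label{two}
e_j\beta_j=2.
\end{equation}

By \eqref{Keff} there are an integer $N>0$ and a rational section $\Xi$ of $K_{\overline\cH}^{\ot N}$ whose divisor is $N\Theta+N\sum(e_j\beta_j-1)D_j$. Taking the product of its translates, and increasing $N$, we may assume that $\Xi$ is invariant under $S_{84}$. Since every $e_j\beta_j-1$ exceeds $-1$ and the boundary has normal crossings, $|\Xi|^{2/N}$ is integrable.

On $\cH$ the divisor of $\Xi$ is $N\Theta$. So $\Xi$ is locally the $N$-th power of a holomorphic form. It remains to show that this root is single valued on $\cH/S_{84}$.

\step{4} We examine a collision of two branch points, that is, a general point of a divisor $D_j$ with $k_j=2$. Write $e=e_j$. The two transpositions generate a dihedral group of order $2e$. Let it act on $\C^2$ with invariants
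\[w=y_1y_2,\qquad z=y_1^e+y_2^e.\]
Near the collision, the $G$-cover is induced from the curve $y_1y_2=w$ over the $z$-line, which is branched at $z=\pm2w^{e/2}$. This gives a flat family of $G$-covers of $\PP^1$ over a polydisc. Its coordinates are $w$ and the remaining moduli of the branch points. A loop around $w=0$ is the $e$-th power of the half twist, and this is the least power that fixes the two transpositions.

The family of admissible covers is obtained by putting $w=u^2$ and blowing up the resulting singularities of type $A_1$. Here $u$ is a transversal coordinate to $D_j$. The bundle $\cL$ has degree $\lfloor2\mu\rfloor=0$ on the new component, so it is pulled back from $\PP^1$. As the singularities are rational, the blowup does not change $R\pi_*(E_\rho\ot\cL)$. Therefore $\Theta$ is pulled back from the polydisc with coordinate $w$, and its multiplicity along $D_j$ is an even number $2o$.

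By \eqref{two}, $\Xi$ vanishes to order $N(2o+1)$ along $u=0$. Since $dw=2u\,du$, it vanishes to order $No$ along $w=0$. So the $N$-th root of $\Xi$ has trivial monodromy around $w=0$.

\step{5} Pull the root back to a component $Y'$ of $\widetilde X_{84}$ consisting of tuples that generate $G$ and have product $1$. Its monodromy is a character of $\pi_1(Y')$, the stabilizer of a tuple. By \cite{WW} this group is generated by powers of half twists. Each of them is conjugate to a power of one of the loops in Step 4. Hence the character is trivial.

A general fibre of $Y'\to\cH/S_{84}$ parametrizes an unramified point of the Galois closure, together with an affine coordinate on $\PP^1$ having its pole at the image of that point. This fibre is connected. So the root descends to a dense open subset of $\cH/S_{84}$, where it is holomorphic, nonzero and square integrable.
\end{proof}

We can now prove the main result.

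\begin{theorem}\label{main}
For every $n\geq7$, the Nichols algebra $\NB(V_n)$ has a primitive new relation of degree $83$. Consequently $HC^1(\FK_n)$ is nonzero in degree $83$, the map $\FK_n\to\NB(V_n)$ is not injective, and $\NB(V_n)$ is not quadratic.
\end{theorem}

\begin{proof}
Let $Y$ be a component as in Section \ref{sechur}, made of $83$-tuples that generate $S_7$ and whose product is a transposition. The corresponding covers of $\PP^1$ are simply branched at $83$ finite points and at infinity. This defines a map $Y\to\cH/S_{84}$ whose fibres are finite unions of $\C^*$-orbits. Since $\dim Y=82$, the map is dominant. Theorem \ref{form} and Proposition \ref{transfer} give the relation, and the remaining assertions follow from Section \ref{secalg}.
\end{proof}

For a root system $\Phi$, Bazlov \cite{Baz} considers the space $V_\Phi$ spanned by symbols $[\alpha]=-[-\alpha]$, $\alpha\in\Phi$, with braiding $[\alpha]\ot[\beta]\mapsto[s_\alpha\beta]\ot[\alpha]$. If $\Phi$ contains a subsystem of type $A_6$, then the local system of $V_7$ is a direct summand of that of $V_\Phi$. So Theorem \ref{criterion} also gives the following.

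\begin{corollary}
The Nichols algebra $\NB(V_\Phi)$ has a new relation of degree $83$ when $\Phi$ is of type $D_n$ with $n\geq7$, of type $E_7$, or of type $E_8$.
\end{corollary}

\begin{remark}
These algebras are defined over $\mathbb Q$, so the results hold over every field of characteristic zero. We do not claim that $83$ is the lowest degree in which $\FK_7$ and $\NB(V_7)$ differ, and we do not know whether $\FK_6$ is a Nichols algebra.
\end{remark}

\end{document}
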